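\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{LM}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathfrak{O}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\pp}{\mathbf{p}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Sh}{Sh}

\begin{document}

\title[The Shalika fundamental lemma]{The fundamental lemma and smooth transfer for the Shalika subgroup of $GL_{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Friedberg and Jacquet proposed to compare the relative trace formula for the Shalika and Whittaker periods with a Kuznetsov trace formula, and in 1996 they proved the fundamental lemma for the unit element on $GL_4$. We prove the fundamental lemma between $GL_{2n}$ and $SO_{2n+1}$ for every $n$, for the whole spherical Hecke algebra and all relevant orbits, over every $p$-adic field. We also prove smooth transfer in both directions. The proof attaches to each family of orbital integrals a local functional equation, which comes from multiplicity one, and shows that the two functional equations have the same factor.
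\end{abstract}
\maketitle

\section{Introduction}

Jacquet and Shalika showed in 1990 that the pole at $s=1$ of the exterior square $L$-function of a cuspidal representation of $PGL_{2n}$ is detected by its period over the Shalika subgroup \cite{JS}. Functoriality predicts that such a representation comes from $SO_{2n+1}$. Friedberg and Jacquet proposed to see this by comparing the relative trace formula for the Shalika and Whittaker periods with a Kuznetsov formula. Their memoir \cite{FJ} proves the fundamental lemma for this comparison, for the unit element, in the case of $GL_4$.

Since then the local theory of the Jacquet--Shalika integral has been developed in \cite{CM,JLST,Rag}, and Sakellaridis has computed the spherical Shalika functions \cite{Sak}. Mao and Rallis have proved a neighbouring trace identity, for linear periods and the metaplectic group \cite{MR}, and comparisons of this kind now have a general conjectural framework \cite{MWZ}. To our knowledge the fundamental lemma for the Shalika subgroup has nevertheless remained open for $n\geq 3$.

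In this paper we prove it for all $n$ and for the whole spherical Hecke algebra, with no restriction on the residual characteristic (Theorem \ref{FL}). With our representatives the transfer factor is $1$. We deduce that the singular orbital integrals also agree, and that every test function on either group has a smooth transfer to the other (Theorem \ref{ST}).

One step of the proof resembles an argument of Cogdell and Matringe \cite{CM}. They obtain a local functional equation from a multiplicity one statement: Shalika forms inject into linear forms, and for a generic parameter a form is determined by its restriction to the bottom piece of a filtration. A similar principle applies to orbital integrals. After smoothing, an orbital integral extends to the Shalika model of a principal series and satisfies a functional equation there. Its factor is a Laurent polynomial, which can be read off on the bottom piece of the Bruhat filtration. We compute this factor on both groups and find the same integral. The uniqueness of Shalika functionals, which Jacquet and Rallis proved by the same injection into linear forms \cite{JR}, then lets us return to the Hecke algebra.

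On the orthogonal side, the integral that we find is a $p$-adic version of the formula of Gerasimov, Lebedev and Oblezin for real Whittaker functions \cite{GLO}, which extends that of Givental \cite{Giv}. The main new point is that the Shalika subgroup produces the same integral. Our results are local and nonarchimedean; we do not treat the archimedean transfer or the spectral sides of the global formulas.

\section{Preliminaries}

Let $F$ be a finite extension of $\mathbb Q_p$. We write $\OO$ for its integers, $\varpi$ for a uniformizer, $\val$ for the valuation and $q$ for the size of the residue field. We fix an additive character $\psi$ of conductor $\OO$. Haar measures give volume $1$ to the integral points, except that $d^\times x=dx/|x|$. Vectors are rows unless we say otherwise, and $\rho$ denotes right translation.

Put $G_n=GL_{2n}(F)$ and $K_n=GL_{2n}(\OO)$. Let $N_n$ be the upper unipotent subgroup, with the character $\psi(u)=\psi(\sum_i u_{i,i+1})$. Let $e_1,\dots,e_{2n}$ be the standard basis and put $\bar e_k=e_{2n+1-k}$. We identify the dual number $x+y\e$, where $\e^2=0$, with the block $\left(\begin{smallmatrix}x&y\\0&x\end{smallmatrix}\right)$. The Shalika subgroup and its character are
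\[
S_n=GL_n(F[\e])\subset G_n,\qquad \Theta(h(1+Y\e))=\psi(\Tr Y)\quad (h\in GL_n(F),\ Y\in M_n(F)).
\]
This is the usual pair, conjugated by the shuffle permutation of \cite{JS}, and $\Theta=\psi$ on $S_n\cap N_n$. The group $S_n$ is the centralizer of the scalar matrix $\e$. Hence the coset $S_ng$ is determined by $\e_g=g^{-1}\e g$.

On $F^{2n+1}$ we put $\bar e_k=e_{2n+2-k}$ and take the quadratic form
\[
Q\Big(\sum_{k=1}^n(X_ke_k+Y_k\bar e_k)+Ze_{n+1}\Big)=\sum_{k=1}^nX_kY_k+Z^2,
\]
with polar form $\langle v,w\rangle=Q(v+w)-Q(v)-Q(w)$. Let $G'_n=SO(Q)$. Let $K'_n$ be its subgroup of integral matrices and $N'_n$ its upper unipotent subgroup, with the character $\psi(u)=\psi(\sum_{i\leq n}u_{i,i+1})$.

Let $\cC_n$ be the space of functions on $G_n$ which are right invariant under an open subgroup and satisfy $\phi(sg)=\Theta(s)\phi(g)$ for $s\in S_n$. Let $\cS_n$ be the subspace of functions with compact support modulo $S_n$. We write $\1_n\in\cS_n$ for the function supported on $S_nK_n$ and equal to $1$ on $K_n$. We define $\cC'_n$, $\cS'_n$ and $\1'_n$ in the same way on $G'_n$, with $(N'_n,\psi)$ in place of $(S_n,\Theta)$.

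Let $0\leq k\leq n$ and $A\in GL_k(F)$. For $g\in G_{n-k}$ we define $\iota_k(A,g)\in G_n$ by its rows. For $i\leq k$, rows $2i-1$ and $2i$ are $\bar e_i$ and $\sum_jA_{ij}e_j$. The remaining rows are those of $g$, placed in the middle $2(n-k)$ columns. For $g'\in G'_{n-k}$ we put $\eta=(-1)^{n-1}$ and define $\iota'_k(A,g')\in G'_n$ by
\[
\bar e_i\mapsto\eta\sum_jA_{ij}e_j,\qquad e_i\mapsto \eta\sum_j({}^t\!A^{-1})_{ij}\bar e_j\qquad(i\leq k),
\]
and by $(-1)^kg'$ on the middle coordinates. For $a\in (F^\times)^n$ we put
\[
x_a=\iota_n(\diag(a),1),\qquad y_a=\iota'_n(\diag(a),1).
\]

Let $\Delta_k(g)$ be the determinant of the $k\times k$ matrix whose $(i,j)$ entry is the $e_j$-coordinate of $\bar e_i\e_g$. Let $\Delta'_k(g')$ be the same determinant formed with the vectors $\eta\bar e_ig'$. The maps $\Delta=(\Delta_1,\dots,\Delta_n)$ and $\Delta'=(\Delta'_1,\dots,\Delta'_n)$ are constant on the double cosets $S_ngN_n$ and $N'_ng'N'_n$, and
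\[
\Delta_{k+j}(\iota_k(A,g))=\det A\cdot\Delta_j(g),\qquad \Delta'_{k+j}(\iota'_k(A,g'))=\det A\cdot\Delta'_j(g').
\]
Let $U_k\subset N_n$ and $U'_k\subset N'_n$ be the unipotent radicals of the standard parabolic subgroups whose first and last blocks have size $k$, with one block in between.

\begin{LM}\label{open}
The map $(A,g,u)\mapsto\iota_k(A,g)u$ identifies $GL_k(F)\times(S_{n-k}\backslash G_{n-k})\times U_k$ with the open subset $\{\Delta_k\neq0\}$ of $S_n\backslash G_n$. Likewise $\iota'_k$ identifies $GL_k(F)\times G'_{n-k}\times U'_k$ with the open subset $\{\Delta'_k\neq0\}$ of $U'_k\backslash G'_n$.
\end{LM}

\begin{proof}
Let $V_1=\langle\bar e_1,\dots,\bar e_k\rangle$ and $V_2=\langle e_{k+1},\dots,e_{2n}\rangle$. The condition $\Delta_k(g)\neq0$ says that $V_1\e_g$ is a complement to $V_2$. In that case $\{v\in V_2\mid v\e_g\in V_2\}$ is an $\e_g$-stable complement to $V_1$ in $V_2$. So $\e_g$ defines a splitting of the flag $V_1\subset V_2$. The group $U_k$ acts simply transitively on such splittings, and the splitting is the standard one exactly when $g\in S_n\iota_k(A,g_1)$ for some $A$ and $g_1$. The second statement is the description of the open Bruhat cell.
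\end{proof}

By iteration, $(a,u)\mapsto S_nx_au$ and $(a,u)\mapsto N'_ny_au$ are homeomorphisms onto the open sets where no $\Delta_k$, respectively no $\Delta'_k$, vanishes. The regular orbital integrals of $\phi\in\cS_n$ and $\phi'\in\cS'_n$ are the locally constant functions
\[
I(a,\phi)=\int_{N_n}\phi(x_au)\psi^{-1}(u)du,\qquad J(a,\phi')=\int_{N'_n}\phi'(y_au)\psi^{-1}(u)du.
\]
We say that $\phi$ and $\phi'$ \emph{match} if these two functions are equal.

If $\e_g$ is integral and $\Delta_k(g)$ is a unit, the splitting above is defined over $\OO$. So for $a=(1,\dots,1)$ the element $x_au$ lies in $S_nK_n$ only when $u$ is integral. The same is well known for $y_au$ and $N'_nK'_n$. Therefore
\begin{equation}\label{one}
I((1,\dots,1),\1_n)=J((1,\dots,1),\1'_n)=1.
\end{equation}

We will use the stable integrals of Lapid and Mao \cite[\S2]{LM}. As uniformity matters to us we include a proof, which uses the compact open subgroups of Rodier \cite{Rod}.

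\begin{prop}\label{stable}
Let $(G,N)$ be $(G_n,N_n)$ or $(G'_n,N'_n)$, and let $K_0$ be a compact open subgroup of $G$. There is a compact open subgroup $U_0$ of $N$ such that, for every bi-$K_0$-invariant function $m$ on $G$, the integral $\int_Um(u)\psi^{-1}(u)du$ is the same for all compact open subgroups $U\supset U_0$ of $N$.
\end{prop}

\begin{proof}
Let $r$ be the size of the matrices. Write $\psi(u)=\psi(\Tr Eu)$ with $E$ a subdiagonal matrix of zeros and ones. Let $E_0$ be the projection of $E$ to the Lie algebra $\mathfrak g$ for the trace form. It is subdiagonal, and all its subdiagonal entries are nonzero.

Fix a large $j$ and a diagonal $d\in G$ with $d_i/d_{i+1}=\varpi^{-2j}$. Put $\mathfrak j=d\varpi^jM_r(\OO)d^{-1}$ and $H=G\cap(1+\mathfrak j)$. Then $\psi_H(h)=\psi(\Tr Eh)$ is a character of $H$. The group $H$ is the product of $H\cap N$ and of a lower triangular group contained in $K_0\cap\ker\psi_H$. So the two-sided $\psi^{-1}$-average $m_1$ of $m$ over $H\cap N$ transforms by $\psi_H$ on both sides.

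Suppose that $m_1(u)\neq0$ with $u\in N$. Then $\psi_H(h)=\psi_H(u^{-1}hu)$ on $H\cap uHu^{-1}$. Take $h=\exp X$ with $X\in\mathfrak g\cap p\mathfrak j\cap u\,p\mathfrak j\,u^{-1}$. By duality we obtain $E_1,E_2\in E_0+\mathfrak l$ with $E_1=uE_2u^{-1}$, where $\mathfrak l\subset\mathfrak g$ is the lattice dual to $\mathfrak g\cap p\mathfrak j$.

The set $\varpi^{2j}d^{-1}(E_0+\mathfrak l)d$ shrinks to $E_0$ as $j$ grows. So we may assume that the first standard column vector $c$ is cyclic for every element of $E_0+\mathfrak l$. Since $uc=c$,
\[
u=(c,E_1c,\dots,E_1^{r-1}c)\,(c,E_2c,\dots,E_2^{r-1}c)^{-1}
\]
lies in a compact set independent of $m$. Any $U_0$ containing $H\cap N$ and the part of this set in $N$ will do.
\end{proof}

We regard $z\in(\C^\times)^n$ as an element of the diagonal torus of $Sp_{2n}(\C)$, the dual group of $G'_n$. For a root $\alpha$ of $Sp_{2n}$ put $t_\alpha=q^{-1}$ if $\alpha$ is short and $t_\alpha=0$ if it is long. For a dominant weight $\lambda$ put
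\[
C(z)=\prod_\alpha(1-t_\alpha z^\alpha),\qquad P_\lambda(z)=\sum_{w}w\Big(z^\lambda\prod_{\alpha>0}\frac{1-t_\alpha z^{-\alpha}}{1-z^{-\alpha}}\Big),
\]
where $w$ runs over the Weyl group. The $P_\lambda$ are Laurent polynomials, and $P_0$ is a nonzero constant. We recall three results.

\begin{prop}\label{recall}
\begin{enumerate}
\item \cite{CS} The double cosets $N'_ngK'_n$ which support a $K'_n$-invariant element of $\cC'_n$ are indexed by the dominant weights $\lambda$. The normalized spherical Whittaker function $W_z$ with Satake parameter $z$ takes at the $\lambda$-th representative the value $d'_\lambda\,\mathrm{ch}_\lambda(z)$, where $\mathrm{ch}_\lambda$ is the irreducible character of highest weight $\lambda$.
\item \cite{Sak} A $K_n$-invariant element of $\cC_n$ is supported on the distinct double cosets of the matrices $\diag(\varpi^{\lambda_1},1,\dots,\varpi^{\lambda_n},1)$, with $\lambda$ dominant. Let $\Sh_z$ be the one with values $d_\lambda P_\lambda(z)$ at these matrices. For generic $z$ it is the spherical vector in a Shalika model of the irreducible principal series with Satake parameter $(z,z^{-1})$.
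\item \cite{JR} For an irreducible admissible representation $\pi$ of $G_n$, one has $\dim \mathrm{Hom}_{S_n}(\pi,\Theta)\leq1$.
\end{enumerate}
Here $d_\lambda$ and $d'_\lambda$ are powers of $q^{1/2}$ independent of $z$, and $d_0=d'_0=1$.
\end{prop}

Let $\mu$ be the probability measure on the torus $|z_i|=1$ which is proportional to $\prod_\alpha(1-z^\alpha)dz$, where $dz$ is the Haar measure of mass one.

\begin{cor}\label{inversion}
One has $\1'_n=\int W_z\,d\mu(z)$ and $\1_n=\int \Sh_zC(z)^{-1}d\mu(z)$, pointwise.
\end{cor}

\begin{proof}
The first formula is the orthogonality of characters. For the second, Weyl invariance gives
\[
\int P_\lambda(z)C(z)^{-1}d\mu(z)=\int z^\lambda\prod_{\alpha>0}\frac{1-z^\alpha}{1-t_\alpha z^\alpha}\,dz.
\]
Expanding in positive roots, we find $1$ for $\lambda=0$ and $0$ for the other dominant $\lambda$.
\end{proof}

\section{The comparison of the orbital integrals, for any $n$}

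For $z\in(\C^\times)^n$ let $\chi_k(t)=z_k^{\val t}$. We will work with the normalized principal series
\[
\pi_z=\chi_1\times\chi_1^{-1}\times\dots\times\chi_n\times\chi_n^{-1}
\]
of $G_n$, and with the principal series $\pi'_z$ of $G'_n$ induced from $\chi_n^{-1}\otimes\dots\otimes\chi_1^{-1}$. On either group, Jacquet's integral
\[
\Lambda(\xi)=\int_N\xi(w_0u)\psi^{-1}(u)du,
\]
with $w_0$ an integral representative of the longest Weyl element, converges in a domain defined by inequalities among the $|z_k|$. It extends to all $z$ and spans the space of Whittaker functionals \cite{CS}. We write $\Lambda'$ for it on $G'_n$. For the spherical vector $\xi^0_z\in\pi_z$ with $\xi^0_z(1)=1$, the formula of \cite{CS} gives
\begin{equation}\label{csvalue}
\Lambda(\xi_z^0)=C(z)\prod_k(1-q^{-1}z_k^2).
\end{equation}

\subsection{A Shalika functional on the principal series}

Let $\tau$ be the permutation matrix which exchanges $2k-1$ and $2k$ for every $k$. Let $S_n^-$ be the group of lower triangular matrices over $F[\e]$ with diagonal entries in $1+F\e$. For $\xi\in\pi_z$ we put
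\[
L(\xi)=\int_{S_n^-}\xi(\tau s)\Theta^{-1}(s)ds.
\]
This functional expresses the heredity of Shalika periods under parabolic induction, for which see \cite{Mat}.

\begin{prop}\label{shalika}
When all the $|z_k|$ are small enough, $L$ converges absolutely and belongs to $\mathrm{Hom}_{S_n}(\pi_z,\Theta)$. Moreover $L(\xi_z^0)=\kappa_0\prod_k(1-q^{-1}z_k^2)$, with $\kappa_0>0$ independent of $z$.
\end{prop}

\begin{proof}
Let $S^+$ be the group of upper triangular matrices over $F[\e]$ with diagonal entries in $F^\times$. The integrand, as a function on $S_n$, transforms on the left by the modulus character of $S^+$. As $S^+S_n^-$ has null complement, $L$ is the invariant integral over $S^+\backslash S_n$. This gives the equivariance. It also gives, for some $\kappa_0>0$,
\[
L(\xi)=\kappa_0\int_{GL_n(\OO)}\int\xi(\tau(1+Y\e)k)\psi(-\Tr Y)\,dY\,dk,
\]
where $Y$ runs over the lower triangular matrices.

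It is enough to prove convergence for $\xi=\xi^0_z$. Let $m(k,l)\geq1$ be the largest absolute value of a minor of any size, including the empty one, in the rows $\geq k$ and the columns $\leq l$ of $Y$. Put $\alpha_k=m(k,k-1)$ and $\beta_k=m(k,k)$. These are the norms of the exterior products of the last $2(n-k)+2$ and of the last $2(n-k)+1$ rows of $\tau(1+Y\e)$. They satisfy $\alpha_1=\alpha_{n+1}=1$ and $\alpha_k,\alpha_{k+1}\leq\beta_k$. If $|z_k|\leq q^{-\sigma}$ for all $k$, the Iwasawa decomposition gives
\[
|\xi^0_z(\tau(1+Y\e))|\leq M^{-\sigma},\qquad M=\prod_k\frac{\beta_k^2}{\alpha_k\alpha_{k+1}}.
\]
Since $\alpha_k\leq\beta_{k-1}$, we have $\beta_k\leq\prod_{j\leq k}\beta_j/\alpha_j\leq M$. Thus $M\geq\max(1,|Y_{ij}|)$, and the integral converges for large $\sigma$.

To find the value, integrate first over the diagonal of $Y$. This applies Jacquet's integral in each of the $n$ blocks $GL_2$. The resulting function on $G_n$ equals $\prod_k(1-q^{-1}z_k^2)$ on $K_n$, and it vanishes unless the Iwasawa torus part $t$ satisfies $|t_{2k-1}/t_{2k}|\leq1$ for all $k$. At $1+Y\e$, with $Y$ strictly lower triangular,
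\[
|t_{2k-1}/t_{2k}|=\alpha_k\alpha_{k+1}\,m(k+1,k-1)^{-2}.
\]
As $m(k+1,k-1)\leq\alpha_k,\alpha_{k+1}$, nonvanishing forces all the $\alpha_k$ to be equal. They are then equal to $1$, which means that $Y$ is integral.
\end{proof}

\subsection{The local functional equations}

Fix $\beta\in C_c^\infty((F^\times)^n)$. For $\Phi\in\cC_n$ we put
\[
I_\beta(\Phi)=\lim_U\int_U\int\beta(a)\Phi(x_au)\psi^{-1}(u)\,d^\times a\,du,
\]
where $U$ runs over the compact open subgroups of $N_n$. We define $J_\beta$ on $\cC'_n$ in the same way, using $y_a$.

By Lemma \ref{open}, the linear form $\Phi\mapsto\int\int_{N_n(\OO)}\beta(a)\Phi(x_au)\,du\,d^\times a$ is integration against a smooth compactly supported density on $S_n\backslash G_n$. So Proposition \ref{stable} applies to its value on $\rho(g)\Phi$. The limit is therefore attained at a subgroup $U$ which depends only on $\beta$ and on an open subgroup fixing $\Phi$. In particular, on $K_n$-invariant functions $I_\beta$ is a finite linear combination of evaluations. We also have
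\[
I_\beta(\rho(u)\Phi)=\psi(u)I_\beta(\Phi)\quad(u\in N_n),\qquad I_\beta(\phi)=\int\beta(a)I(a,\phi)d^\times a\quad(\phi\in\cS_n).
\]
The same statements hold for $J_\beta$.

Let $\Psi$ be a function on $N_n$, or on $N'_n$. Let $\xi_\Psi$ be the function with the left equivariance of $\pi_z$, or of $\pi'_z$, which vanishes off the open Bruhat cell and satisfies
\[
\xi_\Psi(w_0u)=\psi(u)\Psi(u).
\]
The $\xi_\Psi$ with $\Psi$ smooth and compactly supported form the bottom piece of the Bruhat filtration. We write $\xi_U$ when $\Psi$ is the characteristic function of $U$. For $\xi\in\pi_z$ and $\xi'\in\pi'_z$, put $\Sh_\xi(g)=L(\rho(g)\xi)$ and $W_{\xi'}(g)=\Lambda'(\rho(g)\xi')$.

\begin{prop}\label{FE}
For $z$ in the domain of convergence of $L$, respectively of $\Lambda'$, there are scalars $\gamma(z,\beta)$ and $\gamma'(z,\beta)$ such that
\[
I_\beta(\Sh_\xi)=\gamma(z,\beta)\Lambda(\xi),\qquad J_\beta(W_{\xi'})=\gamma'(z,\beta)\Lambda'(\xi')
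\]
for all $\xi$ and $\xi'$. For every $U$ containing a subgroup which is independent of $z$,
\begin{equation}\label{bottom}
\begin{aligned}
\gamma(z,\beta)&=\int\beta(a)L(\rho(x_a)\xi_U)d^\times a,\\
\gamma'(z,\beta)&=\int\beta(a)\Lambda'(\rho(y_a)\xi_U)d^\times a.
\end{aligned}
\end{equation}
Moreover $\gamma'(z,\beta)=J_\beta(W_z)$ is a Laurent polynomial in $z$.
\end{prop}

\begin{proof}
The map $\xi\mapsto I_\beta(\Sh_\xi)$ is a Whittaker functional, so it is a multiple of $\Lambda$. The vector $\xi_{N_n(\OO)}$ is Iwahori invariant for all $z$, and $\Lambda$ takes the value $1$ on it. Its integral against $\psi^{-1}$ over $U\supset N_n(\OO)$ is $\xi_U$. This gives the first formula in \eqref{bottom}, and $G'_n$ is treated in the same way. For the last statement, take $\xi'$ spherical and use Proposition \ref{recall}(1).
\end{proof}

\subsection{An integral representation for the two factors}

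For $a,b\in(F^\times)^r$ and $a'\in(F^\times)^{r-1}$ we put
\[
\Omega(a,b,a')=\sum_{k=1}^r\frac{b_k}{a_k}+\sum_{k=1}^{r-1}\Big(\frac{a_{k+1}}{b_k}+\frac{a'_k}{b_k}+\frac{b_{k+1}}{a'_k}\Big)-\frac1{b_r},
\]
\[
c(a,b,a')=\frac{\prod b_k^2}{\prod a_k\prod a'_k},\qquad \nu_r(a)=\prod_{k=1}^r|a_k|^{r-k+1/2}.
\]
A \emph{pattern} $\pp$ is a family of vectors $a^{(r)},b^{(r)}\in(F^\times)^r$ for $1\leq r\leq n$. Its top row is $a^{(n)}$. We put
\[
\Omega(\pp)=\sum_r\Omega(a^{(r)},b^{(r)},a^{(r-1)}),\qquad \wt(\pp)=\big(\val c(a^{(r)},b^{(r)},a^{(r-1)})\big)_r\in\Z^n.
\]
Thus $\Omega$ is a signed sum of distinct monomials. We write $d^\times\pp$ for the product of the measures $d^\times x$ over the coordinates outside the top row.

\begin{LM}\label{stepG}
There is a rational map $\pp\mapsto u(\pp)\in N_n$ such that, for every measurable $\Psi$,
\begin{equation}\label{pattern}
L(\rho(x_a)\xi_\Psi)=\nu_n(a)^{-1}\int_{a^{(n)}=a}z^{\wt(\pp)}\psi(\Omega(\pp))\Psi(u(\pp))\,d^\times\pp.
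\end{equation}
Each side converges absolutely if the other does. Moreover:
\begin{enumerate}
\item The terms of $\Omega$ are partitioned among the entries $u(\pp)_{j,j+1}$ at the simple roots and a remainder $\Omega_0$. Here $\Omega_0$ consists of the terms $-1/b_r$.
\item The diagonal torus acts on patterns, multiplying each coordinate by a character, in such a way that $\Omega_0$ is invariant and $u(\pp\cdot t)=t^{-1}u(\pp)t$.
\end{enumerate}
\end{LM}

\begin{proof}
We use induction on $n$, the case $n=0$ being empty. Write $s\in S_n^-$ as $s'r$, where $s'\in S_{n-1}^-$ and $r$ differs from the identity only in its last row over $F[\e]$. Let this row be $(X_k+Y_k\e)_{k\leq n}$, with $X_n=1$. Write $\e_a$ for $\e_{x_a}$, so that $\bar e_k\e_a=a_ke_k$ for $k\leq n$. The last two rows of $rx_a$ are
\[
v=\sum_{k\leq n}(a_kY_ke_k+X_k\bar e_k),\qquad v\e_a=\sum_{k\leq n}a_kX_ke_k.
\]
Put $a_{n+1}=Y_{n+1}=1$ and $X_{n+1}=0$. Put $[i,j]=Y_iX_j-X_iY_j$ and $D_k=[k,k+1]$, so that $D_n=-1$. Off a null set the $Y_k$ and the $D_k$ are nonzero, and we take as new coordinates
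\[
b_k=a_{k+1}\frac{Y_{k+1}}{Y_k}\quad(k\leq n),\qquad a'_k=a_{k+2}\frac{D_{k+1}}{D_k}\quad(k\leq n-1).
\]

For $k\leq n$, the $i$-th coordinate of $Y_kv\e_a-X_kv$ is $a_i[k,i]$ when $i\leq n+1$. Let $v_k$ be this vector with its first $k$ coordinates replaced by zero. Let $u_1\in N_n$ be the matrix whose rows $1$, $k+1$ and $2n+1-k$ are respectively
\[
\frac{v}{a_1Y_1},\qquad\frac{v_k}{a_{k+1}D_k}\quad(k\leq n),\qquad \bar v_k=\frac1{D_k}\sum_{i\leq k}[i,k+1]\bar e_i\quad(k\leq n-1).
\]
Its first two rows span the plane $\langle v,v\e_a\rangle$. Modulo this plane $\bar v_k\e_a\equiv v_{k+1}/D_k$, which is $a'_k$ times row $k+2$ of $u_1$.

Let $w$ be the permutation matrix with rows $e_3,\dots,e_{2n},e_2,e_1$. We have just shown that $rx_a$, with its last two rows exchanged, equals
\begin{equation}\label{factor}
\begin{pmatrix}I_{2n-2}&*&*\\&\lambda_1&*\\&&\lambda_2\end{pmatrix}
\begin{pmatrix}hx_{a'}&\\&I_2\end{pmatrix}wu_1,\qquad\lambda_1=\frac{a_2D_1}{Y_1},\quad\lambda_2=a_1Y_1.
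\end{equation}
Here $h\in GL_{n-1}(F)$ is the lower unipotent matrix expressing the $\bar e_k$ in terms of the $\bar v_k$. It lies in $S_{n-1}^-$ and $\Theta(h)=1$, so it is absorbed by the integral over $s'$.

We next compute the phase. The identity $Y_k[k-1,k+1]=Y_{k+1}D_{k-1}+Y_{k-1}D_k$ gives, for $2\leq k\leq n$,
\[
\begin{aligned}
(u_1)_{k,k+1}&=\frac{a_{k+1}[k-1,k+1]}{a_kD_{k-1}}=\frac{b_k}{a_k}+\frac{a'_{k-1}}{b_{k-1}},\\
(u_1)_{2n+1-k,2n+2-k}&=\frac{[k-1,k+1]}{D_k}=\frac{b_k}{a'_{k-1}}+\frac{a_k}{b_{k-1}}.
\end{aligned}
\]
In the second line with $k=n$ we have used that row $n+1$ of $u_1$ is $\sum X_i\bar e_i$. Also $(u_1)_{1,2}=b_1/a_1$ and $\Theta^{-1}(r)=\psi(-Y_n)=\psi(-1/b_n)$. Hence
\[
\Theta^{-1}(r)\psi(u_1)=\psi(\Omega(a,b,a')).
\]

We now compute the measure. Put $A=\prod a_k$ and $A'=\prod a'_k$. Then $\lambda_1\lambda_2=-A/A'$ and $\lambda_1/\lambda_2=-c(a,b,a')$. The function $g\mapsto|\det g|^{-1}\xi_\Psi(\diag(g,I_2)wu_1)$ on $G_{n-1}$ is $\psi(u_1)\xi_{\Psi_1}$, where $\Psi_1(u)=\Psi(\diag(I_2,u)u_1)$. So \eqref{factor} contributes $\chi_n(c(a,b,a'))$ and the positive factor
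\[
|A'|\,|\lambda_1|^{3/2-n}|\lambda_2|^{1/2-n}=|A'|\,|A/A'|^{3/2-n}|a_1Y_1|^{-1}.
\]
For fixed $Y$, the map $X\mapsto(D_1,\dots,D_{n-1})$ is triangular with Jacobian $\pm Y_2\cdots Y_n$. Therefore
\[
dX\,dY=|Y_1|\prod_{k<n}|D_k|\,d^\times b\,d^\times a'=|Y_1|\prod_{k<n}|a_{k+2}/a'_k|^k\,d^\times b\,d^\times a'.
\]
The product of the last two displays is $\nu_{n-1}(a')\nu_n(a)^{-1}d^\times b\,d^\times a'$. Let $\pp'$ be the pattern of rank $n-1$ contained in $\pp$. Formula \eqref{pattern} and assertion (1) now follow by induction, with $u(\pp)=\diag(I_2,u(\pp'))u_1$. The same changes of variables apply to the absolute values.

For (2), let $t=\diag(t_1,\dots,t_{2n})$. Replace $\e_a$ by $t^{-1}\e_at$ and $v$ by $vt/t_{n+1}$. For $k\leq n$ this multiplies $(X_k,Y_k)$ by $t_{2n+1-k}/t_{n+1}$. It multiplies $a_k$, $b_k$ and $a'_k$ by
\[
t_k/t_{2n+1-k},\qquad t_{k+1}/t_{2n+1-k},\qquad t_{k+2}/t_{2n+1-k}.
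\]
It thus fixes $b_n$, and it replaces $u_1$ by $t^{-1}u_1t$. We let $\diag(t_3,\dots,t_{2n})$ act on $\pp'$; the two actions on $a'$ agree.
\end{proof}

\begin{LM}\label{stepG'}
Lemma \ref{stepG} remains true with $\Lambda'(\rho(y_a)\xi_\Psi)$ on the left side of \eqref{pattern}, for a suitable map $\pp\mapsto u(\pp)\in N'_n$. In this case $\Omega_0$ consists of the terms $b_k/a_k$ and $b_{k+1}/a'_k$.
\end{LM}

\begin{proof}
Let $V_0$ be the orthogonal complement of $\langle e_1,\bar e_1\rangle$. For $\zeta\in V_0$, let $n(\zeta)\in U'_1$ be the element which sends $e_1$ to $e_1+\zeta-Q(\zeta)\bar e_1$ and $v\in V_0$ to $v-\langle v,\zeta\rangle\bar e_1$. Let $w$ exchange $e_1$ and $\bar e_1$ and act by $-1$ on $V_0$. Put $m(t,g)=\diag(t,g,t^{-1})$ for $g\in G'_{n-1}$. Then $\Lambda'(\xi)$ is the integral, against $\psi^{-1}(n(\zeta))d\zeta$, of Jacquet's integral of the function $g\mapsto\xi(m(1,g)wn(\zeta))$.

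We have $y_a=w\,m(\eta a_1,y)$ with $y=y_{(a_2,\dots,a_n)}$. Put $Q_1=Q(\zeta)$, and let $s_\zeta$ be the reflection $v\mapsto v-\langle v,\zeta\rangle\zeta/Q_1$. Applying both sides to $\bar e_1$ and to $V_0$, one checks that $wn(\zeta)w\in U'_1\,m(-Q_1^{-1},-s_\zeta)\,w\,n(\zeta/Q_1)$. Hence
\begin{equation}\label{factor'}
wn(\zeta)y_a\in U'_1\,m\big(-(\eta a_1Q_1)^{-1},g'\big)\,w\,n\Big(\frac{\zeta y}{\eta a_1Q_1}\Big),\qquad g'=-s_\zeta y.
\end{equation}

Write $\zeta=\sum_{k=2}^n(X_ke_k+Y_k\bar e_k)+Ze_{n+1}$. We now put
\[
a_{n+1}=-1,\qquad X_{n+1}=Y_{n+1}=Z,\qquad X_1=1,\qquad Y_1=-Q_1,
\]
and $Q_k=\sum_{i>k}X_iY_i$ for $0\leq k\leq n+1$. Thus $Q_0=Q_{n+1}=0$. For $2\leq i\leq n$ and $2\leq j\leq n+1$, the $e_j$-coordinate of $\bar e_ig'$ is $\eta a_j(\delta_{ij}-X_iY_j/Q_1)$. For $j\leq n$, that of $e_{n+1}g'$ is $-2\eta a_jZY_j/Q_1$.

In Gaussian elimination on the matrix $(\delta_{ij}-X_iY_j/Q_1)$, what is left after the index $k$ is $(\delta_{ij}-X_iY_j/Q_k)$. An element $u$ of $N'_n$ satisfies $\bar e_{k+1}u=\bar e_{k+1}-u_{k,k+1}\bar e_k+\cdots$ for $k<n$, and $e_{n+1}u=e_{n+1}-2u_{n,n+1}\bar e_n+\cdots$. So off a null set $g'=u_1y_{a'}u_2$, with $u_1,u_2\in N'_{n-1}$ and
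\[
a'_k=-a_{k+1}\frac{Q_{k+1}}{Q_k},\qquad(u_1)_{k,k+1}=\frac{X_{k+1}Y_k}{Q_k},\qquad(u_2)_{k,k+1}=-\frac{a_{k+1}X_kY_{k+1}}{a_kQ_k}.
\]
The last two formulas are for $2\leq k\leq n$, with the entries numbered as in $G'_n$. For $k=1$ their right sides are the arguments of $\psi$ in $\psi^{-1}(n(\zeta))$ and in $\psi(n(\zeta y/\eta a_1Q_1))$.

Put $b_k=-a_kX_{k+1}/X_k$. Since $X_kY_k=Q_{k-1}-Q_k$, these right sides are, for $1\leq k\leq n$,
\[
\frac{b_k}{a_k}+\frac{b_k}{a'_{k-1}}\qquad\text{and}\qquad\frac{a_{k+1}}{b_k}+\frac{a'_k}{b_k},
\]
where the terms in $a'_0$ and $a'_n$ are absent. The sum of all of them is $\Omega(a,b,a')$.

From $Q_n=Z^2=\prod(b_k/a_k)^2$ we get $a_1Q_1=\pm c(a,b,a')$. So \eqref{factor'} contributes $\chi_n(c(a,b,a'))|a_1Q_1|^{1/2-n}$. We also have $d\zeta=|Z|\prod_{k<n}|Q_k|\,d^\times b\,d^\times a'$, and
\[
|a_1Q_1|^{1/2-n}|Z|\prod_{k<n}|Q_k|=|a_1|^{1/2-n}\prod_{k<n}\Big|\frac{Q_{k+1}}{Q_k}\Big|^{n-k-1/2}=\frac{\nu_{n-1}(a')}{\nu_n(a)}.
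\]
Absorbing $u_1$ in Jacquet's integral for $G'_{n-1}$ produces the factor $\psi(u_1)$. The formula and assertion (1) follow by induction, with $u(\pp)=m(1,u(\pp')u_2)\,n(\zeta y/\eta a_1Q_1)$.

For (2), replace $y_a$ by $y_at$ and keep $\zeta$ fixed. This multiplies $a_k$ and $b_k$ by $t_k$, and $a'_k$ by $t_{k+1}$. It fixes $u_1$, and it conjugates $u_2$ and $n(\zeta y/\eta a_1Q_1)$ by $t$.
\end{proof}

The two maps $u(\pp)$ are different, so the two integrals in \eqref{bottom} are different truncations of one oscillatory integral. It remains to remove the truncations.

\begin{prop}\label{same}
For $z$ as in Proposition \ref{shalika}, $\gamma(z,\beta)$ is the value at $z$ of the Laurent polynomial $\gamma'(\cdot,\beta)$.
\end{prop}

\begin{proof}
We treat the two groups together. Take $U$ large and normalized by the integral points $T(\OO)$ of the diagonal torus. By \eqref{bottom} and the two lemmas, each factor is an absolutely convergent Laurent series in its domain. Its coefficient of $z^\ell$ is
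\begin{equation}\label{coef}
\int_{\wt(\pp)=\ell,\ u(\pp)\in U}\beta(a)\nu_n(a)^{-1}\psi(\Omega(\pp))\,d^\times\pp\,d^\times a,
\end{equation}
where $a$ is the top row of $\pp$. By the uniqueness of Laurent expansions, \eqref{coef} is independent of $U$.

Call a \emph{shell} the set of patterns whose coordinates have given valuations. We will show that \eqref{coef} is the absolutely convergent sum, over the shells of weight $\ell$, of the integrals of $\beta\nu_n^{-1}\psi(\Omega)$. This sum does not depend on the group, so the proposition will follow.

Choose an open subgroup $T_1$ of $T(\OO)$ whose action preserves $\beta$. It preserves the shells, the measure and the condition $u(\pp)\in U$. So, in \eqref{coef} and in the integral over each shell, we may replace $\psi(\Omega(\pp))$ by its average over $T_1$. By assertions (1) and (2) of the lemmas,
\[
\Omega(\pp\cdot t)=\Omega_0(\pp)+\sum_j\frac{t_{j+1}}{t_j}u(\pp)_{j,j+1},
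\]
where the sum is over the simple roots. The simple roots map $T_1$ onto an open subgroup of a product of copies of $\OO^\times$. The average is therefore bounded, and it vanishes outside a set $R$ on which all the $u(\pp)_{j,j+1}$ are bounded. By dominated convergence as $U$ exhausts the unipotent group, it suffices to prove that
\[
R_\ell=\{\pp\in R\mid \wt(\pp)=\ell,\ \beta(a)\neq0\}
\]
has finite volume.

Let $\mathcal M$ be the set of monomials of $\Omega-\Omega_0$. In rank $r$ we have
\[
c=a_1\cdot\frac{b_1}{a_1}\prod_{k\leq r}\frac{b_k}{a_k}\prod_{k<r}\frac{b_{k+1}}{a'_k},\qquad
c^{-1}=a_1\cdot\frac1{b_r^2}\prod_{k<r}\frac{a_{k+1}}{b_k}\cdot\frac{a'_k}{b_k}.
\]
We use the first identity for $G_n$ and the second for $G'_n$. In either case the factors after $a_1$ are positive powers of elements of $\mathcal M$, and these elements determine $b$ and $a'$ when $a$ is given.

Consider a real vector of valuations with top row zero and weight zero, which is nonnegative on $\mathcal M$. By descending induction on $r$, the identities show that it is zero. By homogeneity there is then $\delta>0$ with the following property: on a shell meeting $R_\ell$, with valuation vector $\mathbf m$, some element of $\mathcal M$ has absolute value $\gg q^{\delta\|\mathbf m\|}$. That monomial occurs in one of the entries $u(\pp)_{j,j+1}$.

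Finally, let $P$ be a polynomial in $d$ variables, of degree at most $2$ in each, whose largest coefficient has absolute value $M$. Then $\{x\in\OO^d\mid |P(x)|\leq1\}$ has volume $\ll M^{-\delta'}$, where $\delta'>0$ and the implied constant depend only on $d$ and $F$. For $d=1$ this follows by factoring $P$ over $\overline F$. The general case follows by induction, according to whether or not $P$, as a polynomial in its last variable, has a coefficient of size at least $M^{1/2}$.

We apply this to the entry $u(\pp)_{j,j+1}$ found above, written in terms of the unit parts of the coordinates and multiplied by their product. We find that $R_\ell$ meets the shell in a set of volume $\ll q^{-\delta\delta'\|\mathbf m\|}$. These bounds are summable.
\end{proof}

\subsection{The fundamental lemma}

Let $f$ belong to the spherical Hecke algebra of $G_n$, with Satake transform $\widehat f$. We write $f'$ for the element of the spherical Hecke algebra of $G'_n$ with $\widehat{f'}(z)=\widehat f(z,z^{-1})$. This is the homomorphism attached to the inclusion $Sp_{2n}(\C)\subset GL_{2n}(\C)$.

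\begin{thm}\label{FL}
For every $n\geq 1$, every $f$ in the spherical Hecke algebra of $G_n$ and every $a\in(F^\times)^n$,
\begin{multline*}
\int_{N_n}\int_{S_n}f(s^{-1}x_au)\Theta(s)\psi^{-1}(u)\,ds\,du\\
=\int_{N'_n}\int_{N'_n}f'(u_1^{-1}y_au_2)\psi(u_1)\psi^{-1}(u_2)\,du_1\,du_2.
\end{multline*}
In particular $\1_n$ and $\1'_n$ match.
\end{thm}

\begin{proof}
The two sides are $I(a,\phi)$ and $J(a,\phi')$, where $\phi=\rho(\check f)\1_n$, $\phi'=\rho(\check f')\1'_n$ and $\check f(g)=f(g^{-1})$. The operators $\rho(\check f)$ and $\rho(\check f')$ multiply $\Sh_z$ and $W_z$ by the same scalar $\widehat{f'}(z)$. By Corollary \ref{inversion},
\[
\phi=\int\widehat{f'}(z)\Sh_zC(z)^{-1}d\mu(z),\qquad\phi'=\int\widehat{f'}(z)W_z\,d\mu(z).
\]

Let $z$ be generic, with all the $|z_k|$ small. By Proposition \ref{recall}(2) and (3), $\Sh_{\xi_z^0}=L(\xi^0_z)P_0^{-1}\Sh_z$. We combine the functional equation of Proposition \ref{FE} with \eqref{csvalue} and Propositions \ref{shalika} and \ref{same}. This gives
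\[
I_\beta(\Sh_z)=\kappa\,C(z)\,J_\beta(W_z),\qquad\kappa=P_0/\kappa_0.
\]
Both sides are Laurent polynomials, so the identity holds for all $z$.

On spherical functions $I_\beta$ and $J_\beta$ are finite combinations of evaluations, so they commute with the integrals over $z$. We obtain $I_\beta(\phi)=\kappa J_\beta(\phi')$ for all $\beta$. Hence $I(a,\phi)=\kappa J(a,\phi')$ for all $a$. The constant $\kappa$ is independent of $f$, and \eqref{one} shows that it is $1$.
\end{proof}

\subsection{The singular orbits and smooth transfer}

A double coset $S_ngN_n$ is \emph{relevant} if $\psi(u)=\Theta(gug^{-1})$ on $N_n\cap g^{-1}S_ng$. Relevant double cosets in $G'_n$ are defined in the same way. Orbits of unipotent groups on quasi-affine varieties are closed, so each relevant double coset carries a convergent orbital integral. Those at the identity are
\[
I_0(\phi)=\int_{S_n\cap N_n\backslash N_n}\phi(u)\psi^{-1}(u)du,\qquad J_0(\phi')=\phi'(1).
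\]
If $u\in N_n$ and $\e_u$ is integral, the vectors $e_{2k-1}$ and $e_{2k-1}\e_u$ are the rows of an element of $N_n(\OO)\cap S_nu$. Hence $I_0(\1_n)=J_0(\1'_n)=1$.

\begin{LM}\label{zero}
The only relevant double coset with $\Delta=0$ is $S_nN_n$. The only one with $\Delta'=0$ is $N'_n$.
\end{LM}

\begin{proof}
Let $g\in G_n$ be relevant. Let $E$ be the subdiagonal matrix with entries $1$, and put $\e^-=g^{-1}\,{}^t\e\,g$. Relevance says that $E-\e^-$ is orthogonal, for the trace form, to the strictly upper triangular matrices which commute with $\e_g$. So there is a matrix $H$ such that $H-E$ is upper triangular and $H-\e^-\in[M_{2n}(F),\e_g]$. The second condition gives $H\e_g+\e_gH=1$.

We now let matrices act on columns. Let $c_0$ be the first standard column and put $c_i=H^ic_0$. Then $c_0,\dots,c_{2n-1}$ are the columns of an element of $N_n$. With $v=\e_gc_0$, induction on $i$ gives
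\[
\e_gc_i=(-H)^iv\quad(i\text{ even}),\qquad\e_gc_i=(-H)^iv+c_{i-1}\quad(i\text{ odd}).
\]
If $v=0$, then $\e_g$ is conjugate to $\e$ under $N_n$, so $g\in S_nN_n$.

Suppose that $v\neq0$. Let $d$ be its degree, that is, the largest $i$ such that $c_i$ occurs in $v$. If $d<n$, then $\e_gv$ has degree $2d$, which contradicts $\e_g^2=0$. So $k=2n-d$ lies between $1$ and $n$. For $i<k$ the vector $\e_gc_i$ has degree $d+i$. Therefore $\Delta_k(g)\neq0$.

The Weyl element of a relevant double coset in $G'_n$ sends each simple root to a simple root or to a negative root. It is thus the product of the longest elements of $G'_n$ and of a standard Levi subgroup $M$ \cite[Lemma 89]{St}. If $M\subset GL_k\times G'_{n-k}$ with $k\geq1$, the cell lies in $\{\Delta'_k\neq0\}$. If $M=G'_n$, we have a diagonal element on which all the simple roots are trivial, and this is the identity.
\end{proof}

Let $N^+$ and $N^-$ be the upper and lower unipotent subgroups of $GL_k(F)$, with $\psi(l)=\psi(\sum l_{i+1,i})$ on $N^-$. Let $\cW_k$ be the space of smooth functions $w$ on $GL_k(F)$, compactly supported modulo $N^-$, such that $w(lA)=\psi^{-1}(l)w(A)$. For each $A$ which is relevant for $N^-\times N^+$, let $O_A(w)$ be the integral of $w(Au)\psi^{-1}(u)$ over $N^+$ modulo the stabilizer. When $A$ is diagonal the stabilizer is trivial; for the other orbits we fix any invariant measure.

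For $\phi$ supported in $\{\Delta_k\neq0\}$ and $\phi'$ supported in $\{\Delta'_k\neq0\}$, put
\[
\begin{aligned}
d_k\phi(A,g)&=\int_{N^-}\int_{U_k}\phi(\iota_k(lA,g)u)\psi(l)\psi^{-1}(u)\,du\,dl,\\
d'_k\phi'(A,g')&=\int_{U'_k}\phi'(\iota'_k(A,g')u)\psi^{-1}(u)\,du.
\end{aligned}
\]
By Lemma \ref{open}, these maps are onto $\cW_k\otimes\cS_{n-k}$ and $\cW_k\otimes\cS'_{n-k}$.

The group $N_n/U_k=N^+\times N_{n-k}\times N^-$ acts in the coordinates of Lemma \ref{open} by $(A,g)\mapsto(l^{-1}Au,gu')$. The action on the orthogonal side has the same form, with $N^-$ now coming from the left copy of $N'_n$. Given a relevant double coset, take the largest $k$ for which $\Delta_k$, or $\Delta'_k$, is nonzero, and apply Lemma \ref{zero} in rank $n-k$. We see that on both sides the relevant double cosets are indexed by an integer $0\leq k\leq n$ and a relevant orbit $A$ in $GL_k(F)$. They are represented by $\iota_k(A,1)$ and $\iota'_k(A,1)$, and their orbital integrals are
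\[
I(A,\phi)=(O_A\otimes I_0)(d_k\phi),\qquad J(A,\phi')=(O_A\otimes J_0)(d'_k\phi').
\]
To apply these formulas to arbitrary $\phi$ and $\phi'$, we first multiply them by a function of $\Delta_k$, or $\Delta'_k$, which lies in $C_c^\infty(F^\times)$ and equals $1$ at $\det A$. In the same way, for $a\in(F^\times)^k$ and $a'\in(F^\times)^{n-k}$,
\begin{equation}\label{descent}
\begin{aligned}
I((a,a'),\phi)&=(O_{\diag(a)}\otimes I(a',\cdot))(d_k\phi),\\
J((a,a'),\phi')&=(O_{\diag(a)}\otimes J(a',\cdot))(d'_k\phi').
\end{aligned}
\end{equation}

We need two known facts. The first is Jacquet's density theorem \cite{J}: if $w\in\cW_k$ and $O_A(w)=0$ for all diagonal $A$, then $O_A(w)=0$ for all relevant $A$.

For the second, call two functions \emph{equivalent} if their difference is a sum of functions $\rho(u)\phi-\psi(u)\phi$, with $u$ in $N_n$ or $N'_n$. By the localization principle \cite[1.4]{Ber}, \cite[\S6]{BZ}, two compactly supported functions with the same relevant orbital integrals are equivalent. This also holds for functions on the closed set $\{\Delta=0\}$. So by Lemma \ref{zero}, any $\phi\in\cS_n$ with $I_0(\phi)=0$ is equivalent to a function vanishing on $\{\Delta=0\}$. By compactness, that function vanishes on $\Delta^{-1}(\omega)$ for some compact open neighbourhood $\omega$ of $0$. The same holds on $G'_n$.

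\begin{LM}\label{density}
Let $n\geq1$ and $\phi'\in\cS'_n$. If $J(A,\phi')=0$ for all $k\geq1$ and all relevant $A\in GL_k(F)$, then $\phi'(1)=0$.
\end{LM}

\begin{proof}
Let $(\ ,\ )$ be the Hermitian pairing given by integration over $N'_n\backslash G'_n$. For $\Phi\in\cC'_n$, Proposition \ref{stable} allows us to put
\[
B(\Phi)=\int_U(\rho(u)\Phi,\phi')\psi^{-1}(u)du
\]
for large $U$. This is unchanged if $\Phi$ or $\phi'$ is replaced by an equivalent function.

By hypothesis, $\phi'$ is equivalent to its truncation to $\Delta'^{-1}(\omega)$, for every $\omega$ as above. If $\Phi\in\cS'_n$ and $\Phi(1)=0$, then $\Phi$ is equivalent to a function vanishing on such a set, and so $B(\Phi)=0$. Hence there is a constant $c$ with $B(\Phi)=c\,\Phi(1)$ on $\cS'_n$. On the functions fixed by a given open subgroup, $B$ only involves the values on a compact set. So the formula holds on all of $\cC'_n$.

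Let $K_0$ be a compact open subgroup fixing $\phi'$. A sufficiently ramified principal series has no $K_0$-fixed vector, and it has a Whittaker function $\Phi$ with $\Phi(1)=1$. Then $B(\Phi)=0$, so $c=0$. It follows that, for large $U$,
\[
\Big\|\int_U\psi^{-1}(u)\rho(u)\phi'\,du\Big\|^2=\mathrm{vol}(U)\,B(\phi')=0.
\]
The function inside the norm is therefore zero, and its value at $1$ is $\mathrm{vol}(U)\phi'(1)$.
\end{proof}

\begin{thm}\label{ST}
\begin{enumerate}
\item If $\phi\in\cS_n$ and $\phi'\in\cS'_n$ match, then $I(A,\phi)=J(A,\phi')$ for every $0\leq k\leq n$ and every relevant $A\in GL_k(F)$. In particular, the fundamental lemma holds for all relevant orbits.
\item Every element of $\cS_n$ matches an element of $\cS'_n$, and conversely.
\end{enumerate}
\end{thm}

\begin{proof}
We prove both statements by induction on $n$. For $n=0$ both spaces are $\C$.

(1) Suppose first that $k\geq1$. Multiplying $\phi$ and $\phi'$ by the same function of $\Delta_k$ and $\Delta'_k$, we may assume that $d_k\phi$ and $d'_k\phi'$ are defined. For diagonal $D\in GL_k(F)$, the functions $(O_D\otimes1)d_k\phi$ and $(O_D\otimes1)d'_k\phi'$ match by \eqref{descent}. By induction, $O_D$ annihilates
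\[
(1\otimes I_0)d_k\phi-(1\otimes J_0)d'_k\phi'\in\cW_k.
\]
By Jacquet's theorem, so does every $O_A$.

Now let $k=0$. By Theorem \ref{FL} we may subtract a multiple of the pair $(\1_n,\1'_n)$ and assume that $I_0(\phi)=0$. The orbital integrals of $\phi$ then vanish on some $\Delta^{-1}(\omega)$. The truncation of $\phi'$ to $\Delta'^{-1}(\omega)$ therefore matches $0$. By the case $k\geq1$ and Lemma \ref{density}, $\phi'(1)=0$.

(2) Let $\phi\in\cS_n$. By Theorem \ref{FL} we may again assume that $I_0(\phi)=0$, and then that $\phi$ vanishes on $\{\Delta=0\}$. By a partition of unity we may assume that it is supported in $\{\Delta_k\neq0\}$ for some $k\geq1$. Write $d_k\phi=\sum w_i\otimes\phi_i$. By induction each $\phi_i$ matches some $\phi'_i$. Choose $\phi'$ with $d'_k\phi'=\sum w_i\otimes\phi'_i$. By \eqref{descent} it matches $\phi$. The other direction is proved in the same way.
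\end{proof}

Statement (2) holds for an additive character of any conductor. Indeed, conjugation by a diagonal element on each group changes $\psi(tx)$ into $\psi(x)$. On both sides it multiplies the parameter $a_k$ by $t^{2(n+1-k)}$, and it multiplies the regular orbital integrals by constants.

\subsection{Comparison with Friedberg and Jacquet, and with Mao and Rallis}

For $n=1$, Theorem \ref{FL} is the isomorphism $SO_3\simeq PGL_2$. For $n=2$ we have $SO_5\simeq PGSp_4$. Up to the choice of representatives and measures, the case of the unit element is then the comparison made in \cite{FJ}, with trivial multiplicative characters. Friedberg and Jacquet compare the exponential sums on the two groups directly. We evaluate none of these sums, apart from the trivial one in \eqref{one}.

The identity of Mao and Rallis \cite{MR} concerns the subgroup $GL_n\times GL_n$ and the metaplectic group, and it is obtained from automorphic descent. Its orbital integrals are not the ones considered here. The use of an explicit spherical Plancherel formula to handle the Hecke algebra, as in Corollary \ref{inversion}, already appears in their work. The reduction of smooth transfer to a comparison at the smallest orbit is in the spirit of the germ expansions of Jacquet and Ye \cite{JY}. In our case the fundamental lemma supplies that comparison.

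Finally, the smallest orbit leads back to the exterior square. Let $\widehat f$ be the character of an irreducible algebraic representation $V$ of $GL_{2n}(\C)$. Theorems \ref{FL} and \ref{ST} give
\[
I_0(\rho(\check f)\1_n)=\int\widehat f(z,z^{-1})\,d\mu(z)=\dim V^{Sp_{2n}(\C)}.
\]
For polynomial $V$, this dimension is the multiplicity of $V$ in the symmetric algebra of $\wedge^2\C^{2n}$. These are the multiplicities which make the unramified integral of Jacquet and Shalika equal to the exterior square $L$-factor.

\begin{thebibliography}{99}

\bibitem{Ber} J. Bernstein, \emph{$P$-invariant distributions on $GL(N)$ and the classification of unitary representations of $GL(N)$ (non-Archimedean case)}, Lecture Notes in Math. 1041, Springer, 1984.

\bibitem{BZ} J. Bernstein and A. Zelevinsky, \emph{Representations of the group $GL(n,F)$ where $F$ is a non-Archimedean local field}, Russian Math. Surveys 31 (1976).

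\bibitem{CS} W. Casselman and J. Shalika, \emph{The unramified principal series of $p$-adic groups II. The Whittaker function}, Compositio Math. 41 (1980).

\bibitem{CM} J. W. Cogdell and N. Matringe, \emph{The functional equation of the Jacquet--Shalika integral representation of the local exterior-square $L$-function}, Math. Res. Lett. 22 (2015).

\bibitem{FJ} S. Friedberg and H. Jacquet, \emph{The fundamental lemma for the Shalika subgroup of $GL(4)$}, Mem. Amer. Math. Soc. 124 (1996), no. 594.

\bibitem{GLO} A. Gerasimov, D. Lebedev and S. Oblezin, \emph{New integral representations of Whittaker functions for classical Lie groups}, Russian Math. Surveys 67 (2012).

\bibitem{Giv} A. Givental, \emph{Stationary phase integrals, quantum Toda lattices, flag manifolds and the mirror conjecture}, Amer. Math. Soc. Transl. Ser. 2, 180 (1997).

\bibitem{J} H. Jacquet, \emph{A theorem of density for Kloosterman integrals}, Asian J. Math. 2 (1998).

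\bibitem{JR} H. Jacquet and S. Rallis, \emph{Uniqueness of linear periods}, Compositio Math. 102 (1996).

\bibitem{JS} H. Jacquet and J. Shalika, \emph{Exterior square $L$-functions}, in Automorphic Forms, Shimura Varieties, and $L$-functions II, Academic Press, 1990.

\bibitem{JY} H. Jacquet and Y. Ye, \emph{Germs of Kloosterman integrals for $GL(3)$}, Trans. Amer. Math. Soc. 351 (1999).

\bibitem{JLST} D. Jiang, D. Liu, B. Sun and F. Tian, \emph{Local Jacquet--Shalika integrals and modifying factors}, arXiv:2609.05220.

\bibitem{LM} E. Lapid and Z. Mao, \emph{A conjecture on Whittaker--Fourier coefficients of cusp forms}, J. Number Theory 146 (2015).

\bibitem{MR} Z. Mao and S. Rallis, \emph{A relative trace identity between $GL_{2n}$ and $\widetilde{Sp}_n$}, Duke Math. J. 152 (2010).

\bibitem{MWZ} Z. Mao, C. Wan and L. Zhang, \emph{BZSV duality for some strongly tempered spherical varieties}, preprint, 2023.

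\bibitem{Mat} N. Matringe, \emph{Shalika periods and parabolic induction for $GL(n)$ over a non-archimedean local field}, Bull. Lond. Math. Soc. 49 (2017).

\bibitem{Rag} R. Raghunathan, \emph{On the exterior square $\varepsilon$-factors of $GL_n$}, arXiv:2607.04908.

\bibitem{Rod} F. Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Lecture Notes in Math. 466, Springer, 1975.

\bibitem{Sak} Y. Sakellaridis, \emph{A Casselman--Shalika formula for the Shalika model of $GL_n$}, Canad. J. Math. 58 (2006).

\bibitem{St} R. Steinberg, \emph{Lectures on Chevalley Groups}, Yale University, 1968.

\end{thebibliography}

\end{document}
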